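\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\KMM}{KMM}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\Ell}{\mathrm{Ell}}
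\newcommand{\can}{\mathrm{can}}
\newcommand{\Real}{\mathrm{Re}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}

\title[Topological realization of non-commutative motives]
{Topological realization of non-commutative motives and the height of secondary $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every smooth complex variety $X$ and every prime $p$, we construct a symmetric monoidal realization of Kontsevich's non-commutative mixed motives over $X$ in local systems of perfect $\KU_p$-modules on $X(\bbC)$. It requires neither the lattice conjecture nor good reduction at $p$. We deduce: (1) a multiplicative map from To\"en's secondary $K$-theory of $X$ to the $T(2)$-local elliptic cohomology of $X(\bbC)$, in the sense of Baas, Dundas and Rognes; (2) the non-vanishing of secondary $K$-theory at chromatic height two, in characteristic zero and at every prime, its motivic version having height exactly two; (3) a splitting of the elliptic cohomology of $X(\bbC)$ off the \'etale secondary $K$-theory of $X$.
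\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Non-commutative motives}
Cisinski and Tabuada \cite{CT} equipped the category $\Mot_k$ of localizing motives over a commutative ring $k$ with a tensor product, for which the universal localizing invariant $\cU$ is symmetric monoidal. The motives of saturated (that is, smooth and proper) dg categories are then dualizable, and the thick subcategory which they generate is Kontsevich's category $\KMM_k$ of non-commutative mixed motives. Hoyois, Scherotzke and Sibilla \cite{HSS} extended these constructions to a quasi-compact and quasi-separated base scheme $X$. We write $\Mot_X^\vee\supseteq\KMM_X$ for the category of all dualizable motives over $X$.

\subsection*{Secondary $K$-theory}
To\"en's secondary $K$-theory $K^{(2)}(X)$ is built from saturated dg categories over $X$ in the way that $K(X)$ is built from perfect complexes. It was compared with non-commutative motives in \cite[\S8.4]{CT}, and this comparison was lifted in \cite[\S6]{HSS} to a map of $E_\infty$-rings
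\begin{equation}\label{eq:Phi}
K^{(2)}(X)\longrightarrow \bbK^{(2)}(X):=K(\KMM_X).
\end{equation}
We call the target \emph{motivic secondary $K$-theory}.

The theory was conceived as an algebraic counterpart of elliptic cohomology; see \cite[\S1]{TV} and \cite[\S1.1]{HSS}. Its topological model is the spectrum $K(\ku)$, the cohomology theory of $2$-vector bundles \cite{BDR,BDRR}. Fix a prime $p$, and put
\[
\Ell:=L_{T(2)}K(\ku).
\]
The analogy raises two questions. Does secondary $K$-theory have chromatic height two? For a complex variety, does it map to the elliptic cohomology of $X(\bbC)$, as algebraic $K$-theory maps to topological $K$-theory?

There is a ring map $K(K(X))\to\bbK^{(2)}(X)$, but a map into a ring cannot show that the ring is non-zero. The secondary Chern character of \cite{TV,HSS} points in the useful direction, but its target is rational in characteristic zero. What is needed is a symmetric monoidal functor from $\KMM_X$ to families of perfect modules over topological $K$-theory. The natural candidate is Blanc's topological $K$-theory of dg categories \cite{Blanc}. However, its finiteness and its K\"unneth formula for saturated dg categories are open problems, as is the related lattice conjecture.

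\subsection*{Topological realization}
Our main result provides such a functor after $p$-completion, which is all that the two questions require. Fix an isomorphism of fields $\bbC\simeq\bbC_p$.

\begin{theorem}[see Theorem~\ref{thm:main}]\label{thm:intro1}
For every smooth complex variety $X$ there is an exact symmetric monoidal functor, natural in $X$,
\[
\Real_X:\Mot_X^\vee\longrightarrow\Fun\big(X(\bbC),\Perf(\KU_p)\big).
\]
It sends the motive of a smooth proper family $Y\to X$ to the local system $x\mapsto\KU_p^{Y_x(\bbC)}$.
\end{theorem}

Thus every family of saturated dg categories has an underlying ``bundle of $p$-adic topological $K$-theories'', which is finite, locally constant, and satisfies the K\"unneth formula.

The proof has a local part and a global part. In the local part the base is a product $\Lambda$ of rings of integers of complete algebraically closed $p$-adic fields. We arrange topological Hochschild homology, with its Frobenius, into a symmetric monoidal localizing invariant over $\Lambda$ (Section~\ref{sec:gauge}). Efimov's rigidity theorem \cite{Efimov} allows us to evaluate it on motives over $\Lambda[1/p]$. A Fredholm argument shows that its values on dualizable motives are finite (Section~\ref{sec:finite}), and we then take Frobenius fixed points (Section~\ref{sec:local}). In the global part we glue over the $p$-adic analytification of $X$, and return to $X(\bbC)$ through the $p$-adic Riemann existence theorem (Section~\ref{sec:global}).

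Here are the consequences for secondary $K$-theory.

\subsection*{Elliptic cohomology}
The second question has a positive answer.

\begin{theorem}[see Theorem~\ref{thm:elliptic}]\label{thm:intro2}
For smooth complex varieties $X$ there are natural maps of $E_\infty$-rings
\[
K^{(2)}(X)\longrightarrow\bbK^{(2)}(X)\longrightarrow K(\KU_p)^{X(\bbC)}\longrightarrow\Ell^{X(\bbC)}.
\]
\end{theorem}

\subsection*{Chromatic height}
For the first question, we determine the height of the motivic theory and obtain the expected lower bound for To\"en's.

\begin{theorem}[see Theorem~\ref{thm:height}]\label{thm:intro3}
Let $X$ be a quasi-compact and quasi-separated scheme having a point of characteristic zero. At every prime $p$,
\[
L_{T(2)}K^{(2)}(X)\neq0,\qquad L_{T(2)}\bbK^{(2)}(X)\neq0,\qquad L_{T(n)}\bbK^{(2)}(X)=0\quad(n\geq3).
\]
If $k$ is an algebraically closed field of characteristic zero, then $\Ell$ is a retract of the $E_\infty$-ring $L_{T(2)}\bbK^{(2)}(k)$.
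\end{theorem}

\subsection*{\'Etale secondary $K$-theory}
By Thomason's theorem \cite{Thomason}, the $T(1)$-local $K$-theory of a smooth complex variety is its $p$-adic topological $K$-theory. We obtain the surjectivity half of the analogous statement at height two. Let $\bbK^{(2)}_\et$ be the \'etale hypersheaf of $T(2)$-local spectra associated to $L_{T(2)}\bbK^{(2)}$.

\begin{theorem}[see Theorem~\ref{thm:etale}]\label{thm:intro4}
For every smooth complex variety $X$, realization induces a map of $E_\infty$-rings $\bbK^{(2)}_\et(X)\to\Ell^{X(\bbC)}$, and this map has a section.
\end{theorem}

\subsection*{Earlier work}
For categories with good reduction, the idea of extracting $p$-adic Galois representations from topological cyclic homology appears in Petrov and Vologodsky \cite{PV}. The refinement of localizing invariants by means of rigidity is due to Efimov and Scholze; see \cite{Efimov,MW}. The recent preprint \cite{Periods} uses refined topological cyclic homology to attach $p$-adic Galois representations to smooth and proper categories over $p$-adic fields. Its key step is that the canonical map and the Frobenius become equivalences on dualizable motives. We therefore claim no novelty for the existence of a $p$-adic realization over a single point, although the proof below does not use \cite{Periods}. What we believe to be new is the realization in families, on $X(\bbC)$, together with Theorems~\ref{thm:intro2}--\ref{thm:intro4}.

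Several techniques are borrowed. The square \eqref{eq:gauge} is a form of the Nygaard decompletion studied by Devalapurkar, Hahn, Raksit and Yuan, by Manam \cite{Manam} and by Mao \cite{Mao}. Proposition~\ref{prop:fredholm} is modelled on the Fredholm property of Clausen--Scholze and Andreychev \cite{Andreychev}. The passage to Frobenius fixed points imitates the \'etale realization of prismatic $F$-crystals \cite{BS}.

\subsection*{Limitations}
We do not prove the lattice conjecture. The $p$-completion of Blanc's theory is $L_{T(1)}K$ \cite{AH}, and it maps to our realization, but we do not know that this map is always an equivalence. We also leave open whether $\Real_X$ is independent of the isomorphism $\bbC\simeq\bbC_p$, whether To\"en's $K^{(2)}$ vanishes above height two, and whether the map of Theorem~\ref{thm:intro4} is an equivalence.

\section{Preliminaries}\label{sec:prelim}

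\subsection{Notations}
The prime $p$ is fixed, and may be equal to $2$. Categories are $\infty$-categories, $\Hom$ is the mapping spectrum, and $K$ is non-connective $K$-theory. A \emph{variety} is a separated scheme of finite type over a field. A \emph{tensor category} is a stable presentably symmetric monoidal category, and a \emph{tensor functor} is a colimit preserving symmetric monoidal functor. We write $M/x$ for the cofiber of multiplication by $x$. We say that $M$ is \emph{killed by $x$} if this multiplication is null-homotopic.

The following two facts will be used repeatedly.

\begin{lemma}\label{lem:even}
Let $A$ be an $E_\infty$-ring with homotopy in even degrees, and let $x\in\pi_0A$ be a non-zero-divisor of $\pi_*A$. Then $M/x$ is killed by $x$, for every object $M$ of an $A$-linear stable category.
\end{lemma}

\begin{proof}
It is enough to treat $M=A$. Since $\pi_1(A/x)=0$, an $A$-linear endomorphism of $A/x$ is determined by the image of $1$ in $\pi_0(A/x)$.
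\end{proof}

\begin{remark}\label{rk:dual}
A symmetric monoidal natural transformation between symmetric monoidal functors is invertible on dualizable objects.
\end{remark}

\subsection{Localizing motives}\label{sub:motives}
Let $X$ be a quasi-compact and quasi-separated scheme. We denote by $\Cat_X$ the category of small idempotent complete $\Perf(X)$-linear stable categories. For $X=\Spec k$, these are the dg categories over $k$ up to Morita equivalence. The dualizable objects of $\Cat_X$ are called \emph{saturated}. As in \cite{CT}, localizing invariants are required to preserve filtered colimits. The universal one, $\cU:\Cat_X\to\Mot_X$, has the following properties.
\begin{itemize}
\item[(M1)] Tensor functors out of $\Mot_X$ correspond to symmetric monoidal localizing invariants \cite[Theorem~7.5]{CT}, \cite[\S5]{HSS}.
\item[(M2)] The unit $\one$ is compact and $\Hom(\one,\cU(\cA))\simeq K(\cA)$ \cite{CT0,BGT,HSS}. We put $K(M):=\Hom(\one,M)$ for any motive $M$.
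\item[(M3)] The tensor category $\Mot_X$ is rigid \cite{Efimov}. In particular, the pairing $K(-\otimes-)$ makes it self-dual. Hence a motive $M$ vanishes if $K(M\otimes\cU(\cB))=0$ for all $\cB$.
\end{itemize}

\subsection{Refinements}\label{sub:refine}
The inclusion of rigid tensor categories into all tensor categories has a right adjoint $\cW\mapsto\cW^{\mathrm{rig}}$. Suppose that $\cW$ is $\omega_1$-presentable and that its $\omega_1$-compact objects form a symmetric monoidal subcategory $\cW^{\omega_1}$. Then $\cW^{\mathrm{rig}}$ is naturally a tensor subcategory of $\Ind(\cW^{\omega_1})$; see \cite[\S4]{Ramzi} and \cite[\S1.1]{MW}. By (M3), every tensor functor $G:\Mot_X\to\cW$ therefore lifts to a tensor functor
\[
G^{\mathrm{ref}}:\Mot_X\longrightarrow\Ind(\cW^{\omega_1}).
\]
This lift is natural in $X$ and in $\cW$.

\subsection{Chromatic localizations of $K$-theory}
Let $T(n)$ be the telescope of a finite complex of type $n\geq 1$, and put $T(0)=\mathbb{S}[1/p]$. Recall that $p$-complete $\KU$-modules are $T(1)$-local. We will use the following theorems.
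\begin{itemize}
\item[(K1)] For $n\geq1$, a $(T(n-1)\oplus T(n))$-equivalence of ring spectra induces a $T(n)$-equivalence on $K$-theory \cite{LMMT,CMNN}; see also \cite{BCM} for $n=1$.
\item[(K2)] We have $L_{T(n)}K(\bbZ)=0$ for $n\geq2$ \cite{Mitchell}.
\item[(K3)] If $k$ is an algebraically closed field of characteristic zero, then $L_{T(1)}K(k)\simeq\KU_p$ as an $E_\infty$-ring, and extensions of such fields induce equivalences \cite{Suslin}. For smooth complex varieties $Y$, there is a natural multiplicative equivalence $L_{T(1)}K(Y)\simeq\KU_p^{Y(\bbC)}$ \cite{Thomason}.
\item[(K4)] We have $L_{T(2)}K(\KU_p)\neq0$; see \cite{AR} for $p\geq5$ and \cite{Yuan} for all $p$.
\end{itemize}
By (K1), the map $\ku\to\KU_p$ identifies $\Ell$ with $L_{T(2)}K(\KU_p)$.

\section{Background on perfectoid rings}\label{sec:perfectoid}
This section introduces the base rings of the local construction and recalls their topological Hochschild homology. Let $C$ be a complete algebraically closed extension of $\bbQ_p$. In this section and the next one, topological Hochschild homology and its variants are implicitly $p$-completed.

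\subsection{Test rings}
\begin{definition}
A \emph{test ring} is a product $\Lambda=\prod_{i\in I}\cO_{C_i}$, where the $C_i$ are complete algebraically closed extensions of $C$. Morphisms of test rings are maps of $\cO_C$-algebras.
\end{definition}

\begin{notation}
A test ring is perfectoid, with tilt $\Lambda^\flat=\prod_i\cO_{C_i}^\flat$. Choose $p^\flat\in\cO_C^\flat$ with $(p^\flat)^\sharp=p$, together with compatible rational powers of it. Let $\varpi^a\in W(\Lambda^\flat)$ be the Teichm\"uller lift of $(p^\flat)^a$. We put
\[
R=\Lambda[1/p],\qquad R^\flat=\Lambda^\flat[1/p^\flat],\qquad F_\Lambda=\textstyle\prod_{i\in I}\bbF_p .
\]
Thus $F_\Lambda$ is the ring of Frobenius fixed points of $R^\flat$. Every $F_\Lambda$-module is flat, and $R^\flat$ is faithfully flat over $F_\Lambda$.
\end{notation}

Choose open and bounded valuation subrings $C_i^+\subset C_i$ containing $\cO_C$. The perfectoid space $\Spa(R,\prod_iC_i^+)$ is called a \emph{product of points}. It is strictly totally disconnected, and every affinoid perfectoid space over $C$ has a $v$-cover by a product of points; see \cite[\S1]{Gleason}. By tilting, every finite \'etale cover of $\Spec R^\flat$ has a section.

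\subsection{Topological Hochschild homology}\label{sub:THH}
Put $A=\TC^-(\Lambda)$ and $A'=\TP(\Lambda)$. By \cite[\S6.1]{BMS}, for a suitable generator $\xi$ of the kernel of $W(\Lambda^\flat)\to\Lambda$ we have
\[
\pi_*A=W(\Lambda^\flat)[u,v]/(uv-\xi),\qquad \pi_*A'=W(\Lambda^\flat)[\sigma^{\pm1}],
\]
where $u$ and $\sigma$ have degree $2$ and $v$ has degree $-2$. There are two $E_\infty$-maps $\can,\varphi:A\to A'$. On $\pi_0$ they are respectively the identity and the Frobenius, and
\[
\can(u)=\xi\sigma,\qquad\can(v)=\sigma^{-1},\qquad\varphi(u)=\sigma,\qquad\varphi(v)=\varphi(\xi)\sigma^{-1}.
\]
Consequently they induce equivalences
\begin{equation}\label{eq:ends}
\can:A[1/v]\xrightarrow{\ \sim\ }A',\qquad\varphi:A[1/u]\xrightarrow{\ \sim\ }A'.
\end{equation}
Moreover $A/v\simeq\THH(\Lambda)$ and $A'/\varphi(\xi)\simeq\THH(\Lambda)^{tC_p}$. Note that $\pi_*(A/v)=\Lambda[u]$ is bounded below, whereas $\pi_*(A/u)=\Lambda[v]$ is bounded above.

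We have $(p,\xi)=(p,\varpi)$ and $(p,\varphi(\xi))=(p,\varpi^p)$. A module over $A$ or $A'$ is called \emph{complete} if it is $(p,\varpi)$-complete.

\begin{notation}
Let $\cW$ and $\cW'$ be the tensor categories of complete $A$-modules and of complete $A'$-modules. Let $\can^*,\varphi^*:\cW\to\cW'$ be the completed extensions of scalars.
\end{notation}

\begin{lemma}\label{lem:coherent}
An $A'$-module killed by $p$ is perfect if and only if its homotopy groups are finitely presented over $\Lambda^\flat$. The same holds for $A'[1/\varpi]$ and $R^\flat$.
\end{lemma}

\begin{proof}
A product of valuation rings is semihereditary. Hence $\Lambda^\flat$ is coherent, and finitely presented $\Lambda^\flat$-modules have projective dimension at most one. The rings $W_n(\Lambda^\flat)$ are also coherent, being nilpotent extensions of $\Lambda^\flat$ by finitely presented ideals. Therefore the $A'$-modules whose homotopy groups are finitely presented over some $W_n(\Lambda^\flat)$ form a thick subcategory, and it contains $A'/p$. A perfect module $P$ killed by $p$ is a retract of $P/p$, so it lies in this subcategory.

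Conversely, if the homotopy groups of $P$ are finitely presented over $\Lambda^\flat$, then $\pi_*P$ has a finite resolution by finitely generated projective $\pi_*A'$-modules. Induction on its length shows that $P$ is perfect. Both arguments apply after inverting $\varpi$.
\end{proof}

The functor $\THH$ is a symmetric monoidal localizing invariant from $\Cat_\Lambda$ to $\THH(\Lambda)$-modules in cyclotomic spectra; see \cite{NS} and \cite[\S3]{AMN}. For $\cA\in\Cat_\Lambda$, put
\[
\TC^-(\cA)=\THH(\cA)^{hS^1},\qquad\TP(\cA)=\big(\THH(\cA)^{tC_p}\big)^{hS^1}.
\]
There are lax symmetric monoidal transformations $\can,\varphi:\TC^-\to\TP$. The next lemma is standard. We include its proof because $\THH(\cA)$ need not be bounded below.

\begin{lemma}\label{lem:circle}
Let $\cA\in\Cat_\Lambda$.
\begin{itemize}
\item[(i)] The $A$-module $\TC^-(\cA)$ is complete, and $\TC^-(\cA)/v\simeq\THH(\cA)$.
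\item[(ii)] The $A'$-module $\TP(\cA)$ is complete, and $\can$ induces an equivalence $\can^*\TC^-(\cA)\simeq\TP(\cA)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Theta$ be an $E_\infty$-ring with even homotopy and a circle action, and let $H$ be an equivariant $\Theta$-module. Let $\chi$ be the standard character of the circle. By evenness there are equivariant Thom isomorphisms $\Theta\otimes S^{\chi^k}\simeq\Sigma^2\Theta$. So $\Theta^{S^1/C_k}$ is the cofiber of the Euler class of $\chi^k$, and it follows that
\[
H^{hS^1}\otimes_{\Theta^{hS^1}}\Theta^{hC_k}\simeq H^{hC_k}\qquad(k\geq1).
\]
Let $e$ be the Euler class of $\chi$. Since the unit spheres $S(n\chi)$ exhaust $ES^1$, we also have
\[
H^{hS^1}\simeq\lim_nH^{hS^1}/e^n,\qquad H^{tC_p}\simeq\colim_n(H\otimes S^{n\chi})^{hC_p}\simeq H^{hC_p}[1/e].
\]
Take $\Theta=\THH(\Lambda)$ and $H=\THH(\cA)$. Then $e$ is a unit multiple of $v$, which divides $\xi$. This gives (i), as well as a $p$-adic equivalence
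\begin{equation}\label{eq:tate}
\TC^-(\cA)\otimes_{A,\can}A'/\varphi(\xi)\simeq\THH(\cA)^{tC_p}.
\end{equation}
Now take $\Theta=\THH(\Lambda)^{tC_p}$ and $H=\THH(\cA)^{tC_p}$, with the residual action. Here $e$ is a unit multiple of $\varphi(v)$. So $\TP(\cA)$ is complete and $\TP(\cA)/\varphi(\xi)\simeq\THH(\cA)^{tC_p}$. By \eqref{eq:tate}, the map in (ii) is an equivalence modulo $(p,\varphi(\xi))$, hence an equivalence.
\end{proof}

\section{The gauge of a dg category}\label{sec:gauge}
The functors $\TC^-$ and $\TP$, with values in $\cW$ and $\cW'$, do not preserve filtered colimits. In this section we modify them so that (M1) applies.

Put $G'(\cA)=\varphi^*\TC^-(\cA)$. The Frobenius induces an $A'$-linear map $G'(\cA)\to\TP(\cA)$.

\begin{definition}
The \emph{gauge} of $\cA\in\Cat_\Lambda$ is the complete $A$-module $G(\cA)$ defined by the cartesian square
\begin{equation}\label{eq:gauge}
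\begin{array}{ccc}
G(\cA)&\longrightarrow&G'(\cA)\\
\big\downarrow&&\big\downarrow\\
\TC^-(\cA)&\xrightarrow{\ \can\ }&\TP(\cA),
\end{array}
\end{equation}
where $A$ acts on the right-hand column through $\can$.
\end{definition}

This is a square of lax symmetric monoidal functors, and it is natural in $\Lambda$.

\begin{proposition}\label{prop:gauge}
The functors $G:\Cat_\Lambda\to\cW$ and $G':\Cat_\Lambda\to\cW'$ are symmetric monoidal localizing invariants. The projections in \eqref{eq:gauge} induce symmetric monoidal equivalences
\[
\can^*G\xrightarrow{\ \sim\ }G'\xleftarrow{\ \sim\ }\varphi^*G.
\]
\end{proposition}

\begin{proof}
The class $v$ acts invertibly on the right-hand column of \eqref{eq:gauge}. Hence $G\to\TC^-$ is an equivalence modulo $v$, and $G/v\simeq\THH$ by Lemma~\ref{lem:circle}(i). The functor $\varphi^*$ kills the modules on which $v$ is invertible, because $\varphi(v)$ is a unit multiple of $\varphi(\xi)$. So $\varphi^*G\simeq G'$. If we invert $v$ and complete, the lower arrow of \eqref{eq:gauge} becomes an equivalence by Lemma~\ref{lem:circle}(ii). So $\can^*G\simeq G'$.

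Whether a lax symmetric monoidal functor is a symmetric monoidal localizing invariant can be tested after applying a jointly conservative family of tensor functors. Extension of scalars along $A'\to A'/\varphi(\xi)$ is conservative on $\cW'$. It carries $G'$ to the $p$-completion of $\THH(-)\otimes_{\THH(\Lambda)}\THH(\Lambda)^{tC_p}$. This proves the assertion for $G'$.

Finally, reduction modulo $v$ and $\can^*$ are jointly conservative on $\cW$: if $W/v=0$, then $W\simeq\can^*W$. They carry $G$ to $\THH$ and to $G'$. This proves the assertion for $G$.
\end{proof}

By (M1), we regard $G$ and $G'$ as tensor functors on $\Mot_\Lambda$.

\section{Finiteness}\label{sec:finite}
In this section we invert $\varpi$ and study the dualizable objects of the resulting categories.

\begin{notation}
Put $\cV=\Ind(\cW^{\omega_1})[1/\varpi]$, and let $L:\cW^{\omega_1}\to\cV$ be the canonical symmetric monoidal functor. The objects $LW$ are compact generators of $\cV$, and
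\[
\Hom(LW_1,LW_2)\simeq\Hom(W_1,W_2)[1/\varpi].
\]
Define $\cV'$ from $\cW'$ in the same way. In both categories we write $\Gamma=\Hom(\one,-)$. Since $\varphi(\varpi)=\varpi^p$, we have tensor functors $\can^*,\varphi^*:\cV\to\cV'$.
\end{notation}

\begin{proposition}\label{prop:fredholm}
Let $Y$ be a dualizable object of $\cV$ killed by $p$. Then $Y$ belongs to the thick subcategory generated by the objects $L(Z/p)$, where $Z\in\cW^{\omega_1}$ and $Z/\varpi$ is a perfect $A$-module.
\end{proposition}

\begin{proof}
The unit of $\cV$ is compact, so $Y$ and $Y^\vee$ are compact. Write them as retracts of objects $LW$ and $LW_1$. Since $Y^\vee$ is a retract of $Y^\vee/p$, we may replace $W_1$ by $W_1/p$ and assume that $W_1$ is killed by $p$. Let $e$ be the idempotent of $LW$ with image $Y$.

The coevaluation and the evaluation of $Y$ give maps $\one\to LW_1\otimes LW$ and $LW\otimes LW_1\to\one$. After multiplication by powers of $\varpi$, they come from maps
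\[
c:A\longrightarrow W_1\widehat\otimes W,\qquad d:W\widehat\otimes W_1\longrightarrow A
\]
in $\cW$. By the triangle identity, the endomorphism $f=(d\otimes1)(1\otimes c)$ of $W$ satisfies $Lf=\varpi^me$ for some $m\geq0$.

Write the $A$-module $W$ as a filtered colimit of perfect modules $Q_j$. As $W_1$ is killed by $p$, completion does not change $(W_1\otimes_A-)/\varpi^{m+1}$. Therefore
\[
\colim_j\big(W_1\widehat\otimes(W/Q_j)\big)/\varpi^{m+1}=0
\]
in $A$-modules, where $W/Q_j$ denotes the cofiber. So for some $Q=Q_j$, with projection $q:W\to W/Q$, the class $(1\otimes q)c$ is divisible by $\varpi^{m+1}$. It follows that $qf=\varpi^{m+1}h$ for some $h:W\to W/Q$. Put
\[
\alpha=q-\varpi h,\qquad Z=\fib(\alpha).
\]
By Lemma~\ref{lem:even}, the maps $\alpha$ and $q$ agree modulo $\varpi$. Hence $Z/\varpi\simeq Q/\varpi$ is perfect. On the other hand $L\alpha=Lq\circ(1-e)$, which gives a fiber sequence
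\[
Y\oplus\Sigma^{-1}Y\simeq\fib(1-e)\longrightarrow LZ\longrightarrow LQ .
\]
Reduce it modulo $p$, and recall that $Y$ is a retract of $Y/p$.
\end{proof}

The next lemma compares the two localizations \eqref{eq:ends}.

\begin{lemma}\label{lem:ends}
Let $Z\in\cW$ be such that $Z/\varpi$ is perfect, and put $P=Z/p$. The natural maps $P\to\can^*P$ and $P\to\varphi^*P$ become equivalences after inverting $\varpi$.
\end{lemma}

\begin{proof}
By \eqref{eq:ends}, the targets are the completions of the $A$-modules $P[1/v]$ and $P[1/u]$. Let $N$ be the cofiber of the first map. Then $N/\varpi$ is the cofiber of $P/\varpi\to(P/\varpi)[1/v]$. It is a sequential colimit of iterated extensions of the modules $\Sigma^{2k}P/(\varpi,v)$, for $k\geq1$. Since $P/\varpi$ is perfect and $A/v$ is bounded below, $N/\varpi$ is bounded below.

The groups $\pi_iN$ are derived $\varpi$-complete, and $(\pi_iN)/\varpi$ injects into $\pi_i(N/\varpi)$. So $N$ is bounded below, and so is $N[1/\varpi]$. But $N$ is killed by $p$, so $\xi=uv$ acts invertibly on $N[1/\varpi]$. This spectrum is thus periodic and bounded below, hence zero.

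For the second map, $N/\varpi$ is built in the same way from the modules $\Sigma^{-2k}P/(\varpi,u)$. These are bounded above, and the same argument applies.
\end{proof}

\begin{theorem}\label{thm:finite}
Let $Y$ be a dualizable object of $\cV$ killed by $p$.
\begin{itemize}
\item[(i)] The maps $\Gamma(Y)\to\Gamma(\can^*Y)$ and $\Gamma(Y)\to\Gamma(\varphi^*Y)$ are equivalences.
\item[(ii)] The object $\can^*Y$ belongs to the thick subcategory of $\cV'$ generated by the unit.
\end{itemize}
\end{theorem}

\begin{proof}
Both conclusions define thick subcategories of $\cV$. By Proposition~\ref{prop:fredholm}, it suffices to verify them for $L(Z/p)$, with $Z/\varpi$ perfect. Then (i) is Lemma~\ref{lem:ends}. For (ii), the complete $A'$-module $\can^*Z$ is perfect modulo $\varpi$. Hence $(\can^*Z)/p$ is perfect by Proposition~\ref{prop:perfect}.
\end{proof}

\section{Realization over a test ring}\label{sec:local}
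In this section we pass from $\Lambda$ to $R=\Lambda[1/p]$ and take Frobenius fixed points.

\subsection{The generic fiber}
Let $\widehat\cV$ and $\widehat\cV'$ be the tensor categories of $p$-complete objects of $\cV$ and $\cV'$. Refine $G$ and $G'$ as in \S\ref{sub:refine}, invert $\varpi$, and complete at $p$. By Proposition~\ref{prop:gauge} we obtain tensor functors and equivalences
\[
G^\an:\Mot_\Lambda\to\widehat\cV,\qquad G'^{\,\an}:\Mot_\Lambda\to\widehat\cV',\qquad
\can^*G^\an\simeq G'^{\,\an}\simeq\varphi^*G^\an,
\]
all natural in $\Lambda$. The endomorphism rings of the units are $B=A[1/\varpi]^\wedge_p$ and $B'=A'[1/\varpi]^\wedge_p$. Their homotopy rings are $W(R^\flat)[u^{\pm1}]$ and $W(R^\flat)[\sigma^{\pm1}]$.

\begin{lemma}\label{lem:local}
Every $p$-complete $B$-module is $T(1)$-local.
\end{lemma}

\begin{proof}
We may assume that $\Lambda=\cO_C$. The cyclotomic trace makes $A$ an algebra over $K(\cO_C)^\wedge_p\simeq\ku_p$. The image of the Bott class in $\pi_2A'$ is a unit multiple of $([\epsilon]-1)\sigma$, where $\epsilon\in\cO_C^\flat$ is a compatible system of primitive $p$-power roots of unity; see \cite[\S1.3]{HN}. The Bott class is therefore non-zero in the graded field $(\pi_*B)/p$. Hence it is invertible in $\pi_*B$, and $B$ is a $\KU_p$-algebra.
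\end{proof}

\begin{proposition}\label{prop:generic}
The tensor functor $G^\an$ factors uniquely through $\Mot_R$, and hence so does $G'^{\,\an}$.
\end{proposition}

\begin{proof}
Since $R\otimes_\Lambda R\simeq R$, the category $\Cat_R$ is a full subcategory of $\Cat_\Lambda$. Both the inclusion and its left adjoint $-\otimes_\Lambda R$ preserve exact sequences and filtered colimits. By (M1), tensor functors out of $\Mot_R$ are thus the tensor functors out of $\Mot_\Lambda$ which invert $\one\to\cU(R)$. The fiber of this map is $N=\cU(\cA)$, where $\cA$ is the category of $p$-power torsion perfect $\Lambda$-modules. We must show that $G^\an(N)=0$.

Let $\cB\in\Cat_\Lambda$. The endomorphism ring of any object of $\cA\otimes_\Lambda\cB$ is a $\bbZ$-algebra in which $p$ is nilpotent, so it is $(T(0)\oplus T(1))$-acyclic. By (K1) and a filtered colimit, $K(\cA\otimes_\Lambda\cB)\otimes T(1)=0$. Then (M2) and (M3) give $N\otimes T(1)=0$.

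Let $Y\in\cV$ be the image of $N$ before $p$-completion. For every $W\in\cW^{\omega_1}$, the spectrum $\Hom(LW,Y)$ is $T(1)$-acyclic. Its $p$-completion is a $B$-module, so it vanishes by Lemma~\ref{lem:local}. Therefore $Y/p=0$.
\end{proof}

\subsection{Frobenius fixed points}
For $M\in\Mot_R$, put $D(M)=\Gamma(G^\an M)$ and $D'(M)=\Gamma(G'^{\,\an}M)$. The functors $\can^*$ and $\varphi^*$ induce lax symmetric monoidal transformations $\can,\varphi:D\to D'$.

\begin{definition}
Let $E_\Lambda(M)$ be the equalizer of $\can,\varphi:D(M)\rightrightarrows D'(M)$.
\end{definition}

The functor $E_\Lambda$ is exact, lax symmetric monoidal, and natural in $\Lambda$. It is the mapping spectrum out of the unit in the equalizer of $\widehat\cV\rightrightarrows\widehat\cV'$, evaluated on the image of $M$. So there is a lax symmetric monoidal transformation $K\to E_\Lambda$. By Lemma~\ref{lem:local} it factors as
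\begin{equation}\label{eq:comparison}
L_{T(1)}K(M)\longrightarrow E_\Lambda(M).
\end{equation}
In particular, $E_\Lambda$ takes values in modules over $L_{T(1)}K(C)\simeq\KU_p$. Let $\beta$ denote the Bott class of this ring.

\begin{theorem}\label{thm:local}
Let $\Lambda$ be a test ring.
\begin{itemize}
\item[(i)] The ring $\pi_*E_\Lambda(\one)$ is even and $p$-torsion free, with reduction $F_\Lambda[\beta^{\pm1}]$ modulo $p$.
\item[(ii)] The functor $E_\Lambda$ is symmetric monoidal from $\Mot_R^\vee$ to $p$-complete $E_\Lambda(\one)$-modules.
\item[(iii)] For $M\in\Mot_R^\vee$, each $\pi_n(E_\Lambda(M)/p)$ is a finitely generated projective $F_\Lambda$-module. Its formation commutes with extension of scalars along morphisms of test rings.
\end{itemize}
For $\Lambda=\cO_C$ we obtain an exact symmetric monoidal functor
\[
E_C:\Mot_C^\vee\longrightarrow\Perf(\KU_p).
\]
\end{theorem}

\begin{proof}
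Let $M\in\Mot_R^\vee$. The object $Y=G^\an(M)/p$ is dualizable in $\widehat\cV$ and is killed by $p$. It is also dualizable in $\cV$. Indeed, tensor products with $Y$ or with its dual need no completion, and the evaluation lifts uniquely from the completed unit to the unit because its source is killed by $p$.

We may therefore apply Theorem~\ref{thm:finite}. By its first part, $\can$ and $\varphi$ are equivalences $D(M)\to D'(M)$. So $E_\Lambda(M)$ is the fiber of $\Phi-1$, where $\Phi=\varphi\circ\can^{-1}$ is an automorphism of $D'(M)$. By its second part, $G'^{\,\an}(M)/p$ lies in the thick subcategory generated by the unit. This has two consequences. First, the map
\[
D'(M)\widehat\otimes_{B'}D'(M_1)\longrightarrow D'(M\otimes M_1)
\]
is an equivalence for all $M_1$, as one checks modulo $p$. So $D'$ is symmetric monoidal on $\Mot_R^\vee$. Second, by Lemma~\ref{lem:coherent}, the $R^\flat$-module $N_n=\pi_n(D'(M)/p)$ is finitely presented.

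The action of $\Phi$ on $N_n$ is bijective and Frobenius semilinear. Each Fitting ideal $J$ of $N_n$ is thus finitely generated and equal to its Frobenius image, so that $J=J^2$. Hence these ideals are generated by idempotents, and $N_n$ is projective. By the correspondence of Lang and Katz \cite[Proposition~3.2.7]{KL}, $N_n$ is the vector bundle associated to an \'etale $\bbF_p$-local system on $\Spec R^\flat$. The map $\Phi-1$ is a finite \'etale cover of this bundle, whose kernel is the local system. Finite \'etale covers of $\Spec R^\flat$ have sections. So $\Phi-1$ is surjective on $N_n$, and the local system is constant on the members of a finite open and closed partition. We conclude that $\pi_n(E_\Lambda(M)/p)=N_n^{\Phi=1}$ is finitely generated projective over $F_\Lambda$, and that
\begin{equation}\label{eq:katz}
\pi_n(E_\Lambda(M)/p)\otimes_{F_\Lambda}R^\flat\xrightarrow{\ \sim\ }\pi_n(D'(M)/p).
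\end{equation}
For $M=\one$, this shows that $E_\Lambda(\one)/p$ has homotopy $F_\Lambda[\beta^{\pm1}]$. Since $E_\Lambda(\one)$ is $p$-complete, (i) follows.

Let $B_1$ be an $E_\Lambda(\one)$-algebra with even, $p$-torsion free homotopy, and let $P$ be an $E_\Lambda(\one)$-module. By Lemma~\ref{lem:even}, $\pi_*(P/p)$ is a graded module over $F_\Lambda[\beta^{\pm1}]$, and it is necessarily flat. The Tor spectral sequence then gives
\begin{equation}\label{eq:flat}
\pi_*\big(P/p\otimes_{E_\Lambda(\one)}B_1\big)\simeq\pi_*(P/p)\otimes_{F_\Lambda}\pi_0(B_1/p).
\end{equation}
Take $B_1=B'$. By \eqref{eq:flat} and faithful flatness, completed extension of scalars to $B'$ is conservative. By \eqref{eq:katz} and \eqref{eq:flat}, it carries $E_\Lambda$ to $D'$ on dualizable motives. As $D'$ is symmetric monoidal there, we obtain (ii).

Let $\Lambda\to\Lambda_1$ be a morphism of test rings, and let $M_1$ be the pullback of $M$. By (ii) and Remark~\ref{rk:dual}, the natural map
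\[
E_\Lambda(M)\widehat\otimes_{E_\Lambda(\one)}E_{\Lambda_1}(\one)\longrightarrow E_{\Lambda_1}(M_1)
\]
is an equivalence. Formula \eqref{eq:flat}, with $B_1=E_{\Lambda_1}(\one)$, completes the proof of (iii).

Finally, if $\Lambda=\cO_C$, then $\KU_p\simeq E_\Lambda(\one)$ by (i). A $p$-complete $\KU_p$-module whose homotopy groups modulo $p$ are finite is perfect.
\end{proof}

\section{Topological realization}\label{sec:global}
In this section we prove the main theorem by gluing the functors $E_\Lambda$. We take $C=\bbC_p$, and identify it with $\bbC$ by the chosen isomorphism.

\begin{theorem}\label{thm:main}
For every smooth complex variety $X$ there is an exact symmetric monoidal functor
\[
\Real_X:\Mot_X^\vee\longrightarrow\Fun\big(X(\bbC),\Perf(\KU_p)\big),
\]
natural in $X$, with the following properties.
\begin{itemize}
\item[(i)] The value of $\Real_X(M)$ at a point $x$ is $E_C(M_x)$.
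\item[(ii)] If $f:Y\to X$ is smooth and proper, then $\Real_X(\cU(\Perf Y))\simeq f_*\KU_p$.
\item[(iii)] If $\cA\in\Cat_X$ is saturated, then the value of $\Real_X(\cU(\cA))$ at $x$ has the same Euler characteristic as the Hochschild complex of $\cA_x$.
\end{itemize}
\end{theorem}

\subsection{Descent}
Given a smooth $C$-variety $U$, let $\cS_U$ be the category of products of points $S$ equipped with a $C$-morphism $S\to U^\an$. We bound cardinalities as in \cite[\S4]{Scholze}. Such an $S=\Spa(R,R^+)$ functorially determines a test ring $\Lambda=R^\circ$. It also determines a morphism $\Spec R\to U$, since $S$ is a finite disjoint union of open subspaces each of which maps to an affine open of $U$. In the next proposition, local systems are \'etale local systems of finite-dimensional $\bbF_p$-vector spaces.

\begin{proposition}\label{prop:descent}
Restriction identifies local systems on $U$ with families of local systems on the objects of $\cS_U$ which are compatible with pullback. For every local system $\bbL$ on $U$, it induces an equivalence
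\[
R\Gamma(U_\et,\bbL)\xrightarrow{\ \sim\ }\lim_{S\in\cS_U^{\mathrm{op}}}\bbL(S),
\]
where the limit is taken in spectra.
\end{proposition}

\begin{proof}
Local systems on $U$ and on $U^\an$ agree by the $p$-adic Riemann existence theorem \cite[Theorem~3.1]{Lutkebohmert}. Their cohomology agrees by \cite{Berkovich} or \cite[Theorem~3.8.1]{Huber}. These results apply to $p$-torsion coefficients because $C$ has characteristic zero. Neither local systems nor their cohomology change when we pass to the $v$-site of $U^\an$ \cite[\S\S9, 14, 15]{Scholze}. Products of points form a basis of this site, and hypersheaves are right Kan extended from a basis \cite[Appendix~A]{Aoki}. Finally, local systems have no higher cohomology on strictly totally disconnected spaces.
\end{proof}

Let $X$ be a smooth $C$-variety and $M\in\Mot_X^\vee$. For $S\in\cS_X$, write $E(M_S)$ for the value of $E_\Lambda$ on the pullback of $M$ to $R$. Define a presheaf of $\KU_p$-modules on the varieties $U$ \'etale over $X$ by
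\[
\cE_M(U)=\lim_{S\in\cS_U^{\mathrm{op}}}E(M_S).
\]
The functor $M\mapsto\cE_M$ is exact and lax symmetric monoidal. A point $x\in X(C)$ gives an object of $\cS_U$ for each \'etale neighborhood $U$ of $x$. It therefore gives a lax symmetric monoidal map from the stalk,
\begin{equation}\label{eq:stalk}
(\cE_M)_x\longrightarrow E_C(M_x).
\end{equation}

\begin{proposition}\label{prop:lisse}
The \'etale homotopy sheaves of $\cE_M/p$ are local systems, and \eqref{eq:stalk} is an equivalence modulo $p$.
\end{proposition}

\begin{proof}
The ring $F_\Lambda$ is the ring of locally constant $\bbF_p$-valued functions on $S$. By Theorem~\ref{thm:local}(iii), the modules $\pi_n(E(M_S)/p)$ are therefore the sections of a compatible family of local systems. Proposition~\ref{prop:descent} provides local systems $\bbL_n$ on $X$ such that $\pi_n(E(M_S)/p)\simeq\bbL_n(S)$, naturally in $S$. For $a\leq b$, put
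\[
\cE^{[a,b]}(U)=\lim_{S\in\cS_U^{\mathrm{op}}}\tau_{[a,b]}\big(E(M_S)/p\big).
\]
By the same proposition, this presheaf has a finite filtration with graded pieces $U\mapsto\Sigma^nR\Gamma(U_\et,\bbL_n)$, for $a\leq n\leq b$. So its $n$-th homotopy sheaf is $\bbL_n$ in this range.

The $n$-th graded piece has homotopy only in degrees between $n-2\dim X$ and $n$. Moreover, limits commute with the limit of the Postnikov tower and preserve upper bounds on homotopy groups. It follows that the presheaves $\pi_n(\cE_M/p)$ and $\pi_n\cE^{[a,b]}$ agree when $a\ll n\ll b$. Thus the $n$-th homotopy sheaf of $\cE_M/p$ is $\bbL_n$. Under this identification, \eqref{eq:stalk} induces the defining isomorphism $(\bbL_n)_x\simeq\pi_n(E_C(M_x)/p)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\cF_M$ be the $p$-completion of the sheaf on the manifold $X(\bbC)$ obtained by pulling back $\cE_M$ from the \'etale site. By Proposition~\ref{prop:lisse}, the homotopy sheaves of $\cF_M/p$ are locally constant. On a manifold, this implies that $\cF_M/p$ is locally constant. Locally constant sheaves on a manifold are closed under extensions and limits, so $\cF_M$ is locally constant too.

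We define $\Real_X(M)$ to be the corresponding functor from $X(\bbC)$ to $p$-complete $\KU_p$-modules. This is exact and lax symmetric monoidal in $M$. By Proposition~\ref{prop:lisse}, evaluation at $x$ identifies $\Real_X$, as a lax symmetric monoidal functor, with $M\mapsto E_C(M_x)$. This proves (i). By Theorem~\ref{thm:local}, it also shows that $\Real_X$ is symmetric monoidal and has perfect values.

Let $g:X'\to X$ be a morphism. Restriction of limits along $\cS_{U\times_XX'}\to\cS_U$ gives maps $g^*\Real_X(M)\to\Real_{X'}(g^*M)$. They are coherent with composition and with tensor products, by the functoriality of limits. They are equivalences by (i). So $\Real$ is natural in $X$.

For (ii), assume first that $X$ is a point. The motives of smooth proper varieties form a full subcategory of $\Mot_C^\vee$ closed under tensor products and duals. On this subcategory $L_{T(1)}K$ is symmetric monoidal, by (K3) and the topological K\"unneth formula. By Remark~\ref{rk:dual}, the map \eqref{eq:comparison} is thus an equivalence
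\begin{equation}\label{eq:variety}
\KU_p^{Y(\bbC)}\xrightarrow{\ \sim\ }E_C(\cU(\Perf Y)).
\end{equation}
In general, put $M=\cU(\Perf Y)$. From (K3) and \eqref{eq:comparison} we get maps $\KU_p^{Y_U(\bbC)}\to\cE_M(U)$, natural in $U$. By Artin's comparison theorem, the source gives $f_*\KU_p$ after pullback to $X(\bbC)$ and $p$-completion. By proper base change, the resulting map $f_*\KU_p\to\Real_X(M)$ is at each point $x$ the equivalence \eqref{eq:variety} for $Y_x$.

For (iii), symmetric monoidal functors preserve Euler characteristics. That of $\cU(\cA_x)$ is the class of the Hochschild complex in $K_0(\bbC)=\bbZ$, by \cite[\S8.5]{CT}.\qed

\section{Applications}\label{sec:applications}
In this section we apply $K$-theory to the functors just constructed.

\subsection{Elliptic cohomology}
\begin{theorem}\label{thm:elliptic}
For smooth complex varieties $X$ there are natural maps of $E_\infty$-rings
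\[
K^{(2)}(X)\longrightarrow\bbK^{(2)}(X)\longrightarrow K(\KU_p)^{X(\bbC)}\longrightarrow\Ell^{X(\bbC)}.
\]
The class of a smooth proper family $f:Y\to X$ is sent to the class of the local system $f_*\KU_p$.
\end{theorem}

\begin{proof}
The first map is \eqref{eq:Phi}, and the last one is induced by $T(2)$-localization. The category $\Fun(X(\bbC),\Perf(\KU_p))$ is the limit of the constant diagram of symmetric monoidal stable categories indexed by $X(\bbC)$. Its $K$-theory therefore maps naturally to $K(\KU_p)^{X(\bbC)}$. Composing with $K(\Real_X)$ gives the middle map. The last assertion is Theorem~\ref{thm:main}(ii).
\end{proof}

\subsection{Chromatic height}
\begin{theorem}\label{thm:height}
Let $X$ be a quasi-compact and quasi-separated scheme having a point of characteristic zero.
\begin{itemize}
\item[(i)] The rings $L_{T(2)}K^{(2)}(X)$ and $L_{T(2)}\bbK^{(2)}(X)$ are non-zero.
\item[(ii)] We have $L_{T(n)}\bbK^{(2)}(X)=0$ for $n\geq3$.
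\item[(iii)] If $X=\Spec k$ with $k$ an algebraically closed field, then $\Ell$ is a retract of the $E_\infty$-ring $L_{T(2)}\bbK^{(2)}(k)$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Every field of characteristic zero embeds into some complete algebraically closed extension $C$ of $\bbQ_p$. Pullback to $C$, followed by the functor $E_C$ of Theorem~\ref{thm:local}, gives ring maps
\[
K^{(2)}(X)\longrightarrow\bbK^{(2)}(X)\longrightarrow K(\KU_p).
\]
The last ring is $T(2)$-locally non-zero by (K4). Hence so are the other two.

(ii) By (M2), the thick subcategory of $\KMM_X$ generated by the unit is $\Perf(K(X))$. So $\bbK^{(2)}(X)$ is an algebra over $K(K(X))$, and hence over $K(K(\bbZ))$. The latter ring is $T(n)$-acyclic for $n\geq3$, by (K1) and (K2).

(iii) The composite
\begin{equation}\label{eq:retract}
K(K(k))\longrightarrow\bbK^{(2)}(k)\longrightarrow K(\KU_p)
\end{equation}
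is induced by $K(k)\to L_{T(1)}K(C)\simeq\KU_p$. This map is a $T(1)$-equivalence by (K3). Its source is $T(2)$-acyclic by (K2), and so is its target. By (K1), the composite \eqref{eq:retract} is a $T(2)$-equivalence.
\end{proof}

\subsection{\'Etale secondary $K$-theory}
Let $X$ be a smooth complex variety. Let $a$ be the left adjoint to the inclusion of \'etale hypersheaves of $T(2)$-local spectra on $X$ into presheaves of spectra. It is symmetric monoidal. Put $\bbK^{(2)}_\et=a\,\bbK^{(2)}$.

\begin{theorem}\label{thm:etale}
The map of Theorem~\ref{thm:elliptic} factors through a map of $E_\infty$-rings
\[
\bbK^{(2)}_\et(X)\longrightarrow\Ell^{X(\bbC)},
\]
which has a section as a map of $E_\infty$-rings.
\end{theorem}

\begin{proof}
The presheaf $\mathcal G:U\mapsto\Ell^{U(\bbC)}$ is a hypersheaf of $T(2)$-local spectra, being the direct image of one on $X(\bbC)$. Together with the naturality in Theorem~\ref{thm:elliptic}, this gives the factorization.

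We claim that the map from the constant presheaf $\Ell$ to $\mathcal G$ induces an equivalence $a\,\Ell\simeq\mathcal G$. Let $N$ be its cofiber, and let $V$ be a finite complex of type $2$. The homotopy groups of $\Ell\otimes V$ are torsion. By Artin's comparison theorem, the \'etale sheaf associated to
\[
U\longmapsto H^i\big(U(\bbC),\pi_j(\Ell\otimes V)\big)
\]
is constant for $i=0$ and zero for $i>0$. The Atiyah--Hirzebruch spectral sequence is concentrated in the range $0\leq i\leq2\dim X$. It follows that all homotopy sheaves of $N\otimes V$ vanish. So, for every hypersheaf $\mathcal H$ of $T(2)$-local spectra,
\[
\Hom(N,\mathcal H)\otimes V^\vee\simeq\Hom(N\otimes V,\mathcal H)=0 .
\]
Since $\Hom(N,\mathcal H)$ is $T(2)$-local, it vanishes. This proves the claim.

Now consider the maps of presheaves of $E_\infty$-rings
\[
K(K(\bbC))\longrightarrow\bbK^{(2)}\longrightarrow\mathcal G,
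\]
where the source is constant. By naturality with respect to $U\to\Spec\bbC$, their composite is \eqref{eq:retract} followed by $K(\KU_p)\to\Ell\to\mathcal G$. The functor $a$ inverts \eqref{eq:retract} and $K(\KU_p)\to\Ell$, which are $T(2)$-equivalences, and it inverts $\Ell\to\mathcal G$ by the claim. Hence $\mathcal G$ is a retract of $\bbK^{(2)}_\et$, and we conclude by evaluating on $X$.
\end{proof}

\appendix
\section{Complete modules with perfect reduction}
This appendix proves the finiteness statement used in Theorem~\ref{thm:finite}. Since $\Lambda^\flat$ is not noetherian, Nakayama's lemma does not suffice, and we supplement it with a computation of lengths.

\begin{proposition}\label{prop:perfect}
Let $Z$ be a complete $A'$-module such that $Z/\varpi$ is perfect. Then $P=Z/p$ is perfect.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:coherent}, we must show that $M=\pi_0P\oplus\pi_1P$ is finitely presented over $\Lambda^\flat$.

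\emph{The case of one point.} Suppose that $\Lambda^\flat=V$ is a valuation ring. A finitely presented torsion $V$-module is a finite sum of cyclic modules. It has a real length $\ell$, normalized by $\ell(V/\varpi)=1$. This length is additive in exact sequences and positive on non-zero modules.

Let $a>0$ be rational. For $b\geq a$, Lemma~\ref{lem:even} gives
\begin{equation}\label{eq:split}
P/(\varpi^b,\varpi^a)\simeq P/\varpi^a\oplus\Sigma P/\varpi^a .
\end{equation}
Taking $b$ to be an integer, we see that $P/\varpi^a$ is perfect. So $N_a=\pi_0(P/\varpi^a)\oplus\pi_1(P/\varpi^a)$ is a finitely presented torsion module. Put $\lambda(a)=\ell(N_a)$.

The sum of $\pi_0$ and $\pi_1$ of the left-hand side of \eqref{eq:split} is an extension of $N_b[\varpi^a]$ by $N_b/\varpi^a$, and these two modules have the same length. If $b_1,\dots,b_r$ are the lengths of the cyclic summands of $N_b$, we obtain
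\[
\lambda(a)=\ell(N_b/\varpi^a)=\sum_{j=1}^r\min(b_j,a)\qquad(0<a\leq b).
\]
As $b$ is arbitrary, $\lambda$ is concave and piecewise linear with non-negative integer slopes. It is therefore affine on $[n_0,\infty)$ for some integer $n_0\geq 1$.

Let $n,c\geq n_0$ be integers. The long exact sequence of $P/\varpi^c\to P/\varpi^{n+c}\to P/\varpi^n$ shows that the cokernel of $N_{n+c}\to N_n$ has length
\[
\tfrac12\big(\lambda(n)+\lambda(c)-\lambda(n+c)\big).
\]
This is a constant $\delta$, independent of $n$ and $c$. The images of the maps $N_{n+c}\to N_n$ are finitely generated and decrease with $c$, so they all coincide. Let $J_n$ be their common value. The tower $(N_n)$ is thus Mittag-Leffler. Since $P$ is complete, $M=\lim_nN_n$, and $M$ surjects onto $J_n$. The exact sequence
\begin{equation}\label{eq:bockstein}
0\longrightarrow M/\varpi^n\longrightarrow N_n\longrightarrow M[\varpi^n]\longrightarrow0
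\end{equation}
now gives $M/\varpi^n\simeq J_n$ and $M[\varpi^n]\simeq N_n/J_n$ for $n\geq n_0$.

By the first isomorphism and derived completeness, $M$ is finitely generated. By the second, the modules $M[\varpi^n]$, for $n\geq n_0$, are finitely presented of the same length $\delta$. So the torsion submodule of $M$ is $M[\varpi^{n_0}]$, and it is finitely presented. The quotient is finitely generated and torsion free, hence free. Therefore $M$ is finitely presented.

We also record a bound. Over a valuation ring, a finitely generated submodule of a module with $s$ generators has $s$ generators. Apply this to \eqref{eq:bockstein} with $n=1$. If $N_1$ has $s$ generators, then $M$ is a sum of $s$ modules of the form $V/(t)$, where $t$ may be zero or a unit.

\emph{The general case.} Write $\Lambda^\flat=\prod_iV_i$, and let $e_i\in\pi_0A'$ be the corresponding idempotents, so that $A'\simeq\prod_ie_iA'$. The map $P\to\prod_ie_iP$ is an equivalence modulo $\varpi$, because $P/\varpi$ is perfect. Both sides are complete, so it is an equivalence.

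By Lemma~\ref{lem:coherent}, the module $\pi_0(P/\varpi)\oplus\pi_1(P/\varpi)$ has a finite number $s$ of generators. By the first case, $e_iM\simeq\bigoplus_{j=1}^sV_i/(t_{ij})$ for each $i$. Putting $t_j=(t_{ij})_i\in\Lambda^\flat$, we obtain $M\simeq\bigoplus_{j=1}^s\Lambda^\flat/(t_j)$, which is finitely presented.
\end{proof}

\end{document}
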